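# Superdiffusion in open spin chains, unitary circuits and anharmonic chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ampelogiannis and Doyon proved that the spin Onsager coefficient of a family of open quantum spin chains is strictly positive, and conjectured that it is infinite. Under the same hypotheses we prove that its finite-time version is of exact order $t^{1/3}$, the Kardar–Parisi–Zhang (KPZ) rate. We also prove their assumption that magnetization is the only extensive conserved quantity. A second argument needs no noise and gives power-law divergence in much greater generality. It applies to finite-range Lindbladians and unitary circuits with nonlinear flux. It also shows that the thermal conductivity and viscosity of a Fermi–Pasta–Ulam–Tsingou (FPUT) chain are never both finite.

## 1. Setting and results

### 1.1 Models

Each model is translation invariant and is first defined on a ring $\mathbb Z_N$. Infinite-chain correlations are limits as $N\to\infty$. We write $P_t$ for the evolution of observables and $A_x$ for the translate of $A$. Each model has a stationary product state $\omega$ and a conserved charge $Q=\sum_xq_x$, where $q$ is a self-adjoint, nonconstant one-site observable.

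**(L) Open quantum chains.** The sites are finite dimensional, and $\omega$ has density matrix proportional to $e^{\mu Q}$, $\mu\in\mathbb R$. The evolution is $P_t=e^{t\mathcal L}$, where $\mathcal L=\sum_x\mathcal L_x$ and
$$\mathcal L_xA=\mathrm i[h_x,A]+\tfrac12\sum_i\big(L_{i,x}^\dagger[A,L_{i,x}]+[L_{i,x}^\dagger,A]L_{i,x}\big).$$
The finitely many operators $h=h^\dagger$ and $L_i$ are local and commute with $Q$. They satisfy *local detailed balance*: $\sum_i[L_{i,x},L_{i,x}^\dagger]=o_{x+1}-o_x$ for some local $o$.

**(U) Unitary circuits.** The sites and state are as in (L), and time is discrete. The map $P_1$ is conjugation by a finite-depth circuit of local gates, whose unit cell is regarded as one site. We assume that $P_1q_x-q_x=j_{x-1}-j_x$ with $j$ local and self-adjoint. In this class $\partial_t$ means a forward difference and $\int_0^t$ means $\sum_{s=0}^{t-1}$.

**(H) FPUT chains.** The equations of motion are
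$$\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=V'(r_x)-V'(r_{x-1}),$$
where $V$ is a polynomial of even degree at least two with positive leading coefficient. Put $e_x=p_x^2/2+V(r_x)$. The state has one-site density proportional to $\exp(-\beta(e_x+\mathsf Pr_x))$, with $\beta>0$ and $\mathsf P\in\mathbb R$. The charge $q$ is a nonconstant affine function of $(r,p,e)$. Local observables are polynomials in finitely many variables.

In each class there is a local current $j$ with $\partial_tP_tq_x=P_t(j_{x-1}-j_x)$. For small $\epsilon$, the tilted states $\omega^\epsilon=\omega(e^{\epsilon Q}\,\cdot\,)/\omega(e^{\epsilon Q})$ are also stationary. The *flux* $\mathsf j$ expresses $\omega^\epsilon(j)$ as a function of $\omega^\epsilon(q)$, and its derivatives are evaluated at $\epsilon=0$. Set
$$\xi_x=q_x-\omega(q),\qquad \chi=\omega(\xi_0^2),\qquad v=\mathsf j',\qquad w_x=j_x-\omega(j)-v\xi_x .$$
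Let $\operatorname{Cov}(A,B)=\omega(A^\dagger B)-\omega(A^\dagger)\omega(B)$ and $S(x,t)=\omega(\xi_0P_t\xi_x)$. For local $g$, define
$$K_g(t)=\frac1t\int_0^t\!\!\int_0^t\sum_x\operatorname{Cov}(P_sg_0,P_{s'}g_x)\,ds\,ds',\qquad D(t)=\frac1t\sum_x(x-vt)^2S(x,t).$$
Let $D_{\rm abs}$ be defined like $D$, with $|S|$ in place of $S$. The Onsager coefficient of [1, 2] is $\mathfrak L=\liminf_{t\to\infty}K_w(t)$, and $D$ is their normal diffusion strength.

The family studied in [1, 2] is the case of (L) with spin-½ sites, $q=\sigma^3$, and
$$\begin{aligned}h_x&=J\sigma_x^+\sigma_{x+1}^-+\bar J\sigma_x^-\sigma_{x+1}^++\Delta\sigma^3_x\sigma^3_{x+1}+\nu\sigma^3_x,\\ L_{i,x}&=a_i\sigma_x^+\sigma_{x+1}^-+b_i\sigma_x^-\sigma_{x+1}^++c_i\sigma^3_x+d_i\sigma^3_{x+1}+e_i\sigma^3_x\sigma^3_{x+1}.\end{aligned}\tag{1}$$
For this family, local detailed balance takes the form [2, §2.3]
$$\sum_i[L_{i,x},L_{i,x}^\dagger]=\frac\kappa2(\sigma^3_{x+1}-\sigma^3_x),\qquad\kappa=\sum_i(|b_i|^2-|a_i|^2).\tag{2}$$
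The flux at magnetization $\mathsf s$ is $\kappa(1-\mathsf s^2)/2$.

### 1.2 Previous results

The concluding theorem of Ampelogiannis's thesis [1], joint with Doyon [2], states that for the family (1) with $\kappa\ne0$,
$$\mathfrak L\ge\frac{(\chi\,\mathsf j'')^2}{8v_{\rm LR}}>0,$$
where $v_{\rm LR}$ is a Lieb–Robinson velocity. Its proof uses the quadratic charges of Prosen [3] and Doyon [4]. Nonlinear fluctuating hydrodynamics [5] predicts growth like $t^{1/3}$, but even $\mathfrak L=\infty$ is left open in [2]. The superdiffusion bounds of [4] depend on unproved clustering of dynamical three-point functions. Recent numerical work supports KPZ scaling for a member of (1) [6] and for chaotic unitary circuits [7].

More is known for classical stochastic systems. Balázs and Seppäläinen [8] proved that $D(t)$ has order $t^{1/3}$ for the asymmetric simple exclusion process. Quastel and Valkó [9], building on Sethuraman [10], transferred this to finite-range exclusion processes, with the lower bound in the Laplace-transform sense. Lower bounds of order $t^{1/4}$ in that sense were proved in [11] and extended to more general lattice gases in [12].

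For deterministic FPUT chains, anomalous transport has been established for the linearized kinetic equation [13]. The divergence in [14] concerns the energy current without subtraction of its conserved part. I know of no previous proof that a subtracted Green–Kubo integral diverges for a nonintegrable deterministic FPUT chain. See [15] for recent accounts.

### 1.3 New results

Let $\mathcal H_1$ be the Hilbert space obtained from local observables and the seminorm $\|A\|_1^2=\sum_x\operatorname{Cov}(A,A_x)$. For the family (1), $P_t$ induces a contraction semigroup on $\mathcal H_1$ [2, Theorem 1]. Its fixed vectors are called *extensive conserved quantities*.

**Theorem 1.** *Consider any chain (1) satisfying (2) with $\kappa\neq0$, at any $\mu\in\mathbb R$.*

*(a) There are constants $0<c<C<\infty$ such that*
$$c\,t^{1/3}\le K_w(t)\le D(t)\le C\,t^{1/3}\qquad\text{for all }t\ge1 .$$
*In particular, $\mathfrak L=\infty$.*

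*(b) Every extensive conserved quantity is a multiple of the magnetization.*

The hypotheses are exactly those of the theorem in [1, 2], and the coherent couplings may be arbitrarily large. Part (b) is the "chaoticity" that is assumed there.

For the general result, define the growth exponent $\alpha(f)=\inf\{a\ge0:f(t)=O(t^a)\}$.

**Theorem 2.** *In class (L), (U) or (H), let $g$ be a self-adjoint local observable with $\omega^\epsilon(g)=\frac12\gamma\epsilon^2+O(\epsilon^3)$, where $\gamma\ne0$. Then*
$$3\alpha(K_g)\ge(1-\alpha(K_g))(1-\alpha(D))\qquad\text{and}\qquad3\alpha(K_g)\ge1-\alpha(D_{\rm abs}).$$

Put $\alpha_*=(5-\sqrt{21})/2=0.2087\ldots$

**Corollary 3.** *In class (L), (U) or (H), if $\mathsf j''\ne0$, then $\alpha(D)\ge\alpha_*$ and $\alpha(D_{\rm abs})\ge1/4$. In particular, $\limsup_{t\to\infty}t^{-1/5}D(t)=\infty$.*

In classes (U) and (H) we have $D=K_w$ by Lemma 6, so the Green–Kubo integral itself diverges. For example, the qutrit circuits of [7] have the strictly convex flux $\frac13(\sqrt{16+9\mathsf q^2}-2)$ at charge density $\mathsf q$. Corollary 3 applies to all of them, at every chemical potential.

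In class (H), let $\pi_x$ be the $L^2(\omega)$ projection of $-V'(r_x)-\mathsf P$ onto the span of $r_x-\omega(r)$ and $e_x-\omega(e)$. The usual subtracted energy and momentum currents are
$$g^e_x=-p_{x+1}(V'(r_x)+\mathsf P),\qquad g^p_x=-V'(r_x)-\mathsf P-\pi_x .$$
Up to constant factors, $K_e=K_{g^e}$ and $K_p=K_{g^p}$ are the finite-time thermal conductivity and viscosity.

**Corollary 4.** *For every FPUT chain, at every temperature and pressure, $\max\{\alpha(K_e),\alpha(K_p)\}\ge\alpha_*$. In particular,*
$$\limsup_{t\to\infty}t^{-1/5}\big(K_e(t)+K_p(t)\big)=\infty .$$
*Moreover, $\alpha(K_e)>0$ unless $K_p$ has the ballistic exponent $\alpha(K_p)=1$.*

No ergodicity assumption is made. Unlike Theorem 1, the corollaries give growth only along a sequence of times, and their exponents are not expected to be sharp. An independent appendix strengthens the almost-everywhere ergodic theorem of [1].

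## 2. Preliminaries

On a ring, use the inner product $\langle A,B\rangle=\omega(A^\dagger B)$ and its norm $\|\cdot\|$. A star denotes the adjoint for this inner product. Constants $c,C>0$ may change from line to line, but never depend on $N$.

In class (L), let $\tilde{\mathcal L}_x$ be obtained from $\mathcal L_x$ by replacing $(h,L_i)$ with $(-h,L_i^\dagger)$. Since these operators commute with the density matrix,
$$\mathcal L_x^*A=\tilde{\mathcal L}_xA+\tfrac12\{o_{x+1}-o_x,A\},\qquad\text{and hence}\qquad\mathcal L^*=\tilde{\mathcal L}.\tag{3}$$
In particular $\mathcal L^*1=0$, which is stationarity. By the Kadison–Schwarz inequality, $P_t$ is a contraction. In classes (U) and (H) it is unitary.

Every contraction $U$ satisfies
$$\|(1-U)f\|^2,\ \|(1-U^*)f\|^2\ \le\ 2\operatorname{Re}\langle f,(1-U)f\rangle,\tag{4}$$
with equality if $U$ is unitary.

**Lemma 5 (locality).** *Fix a local $A$, $\zeta>1$ and $n\ge1$. For all sufficiently large integers $\ell$, all $t\le\ell^{1/\zeta}$ and all $N\ge2\ell+1$,*
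$$\|P^{(N)}_tA-P_t^{(2\ell+1)}A\|\le C\ell^{-n}.$$
*The superscript is the ring size, and the sites of the smaller ring are identified with $[-\ell,\ell]$.*

*Proof.* In class (U) the difference vanishes.

In class (L) we use the Lieb–Robinson estimate [16]. It states that deleting all terms of $\mathcal L$ not supported in $[-\ell,\ell]$ changes $P_tA$ by at most $Ce^{Ct-c\ell}$ in operator norm, uniformly in the volume. Apply it to both rings.

In class (H), write $z_x=(r_x,p_x)$ and start both rings from the same data on $[-\ell,\ell]$. Each ring is stationary. Integrating the time derivative of $|z_x|^{2k}$ therefore gives
$$\mathbb E\sup_{s\le t}|z_x(s)|^{2k}\le C_k(1+t)\qquad\text{for every }k.$$
Choose $\epsilon>0$ with $\epsilon\deg V<1-1/\zeta$. Outside an event whose probability is smaller than every power of $1/\ell$, both rings satisfy $|z_x(s)|\le\ell^\epsilon$ for all $|x|\le\ell$ and $s\le t$.

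Let $\varrho_i(s)$ be the largest difference between the two solutions on $[-i,i]$. On the good event, $\varrho_i(s)\le\Lambda\int_0^s\varrho_{i+1}$ for $i<\ell$, where $\Lambda=C\ell^{\epsilon\deg V}$. Thus
$$\varrho_i(t)\le2\ell^\epsilon(\Lambda t)^{\ell-i}/(\ell-i)! .$$
For fixed $i$ this is exponentially small, since $\Lambda t=o(\ell)$. On the exceptional event, use Hölder's inequality and stationarity. ∎

For local $A,B$, let $G_N(x)=\operatorname{Cov}(P_sA,P_tB_x)$ on the ring, with $-N/2<x\le N/2$. By Lemma 5 it has a limit $G(x)$. For all $\zeta>1$ and $n$, and uniformly in $T\ge1$ and $s,t\le T$,
$$|G_N(x)|+|G(x)|\le C|x|^{-n}\ \text{ if }|x|\ge T^\zeta,\qquad|G_N(x)-G(x)|\le CN^{-n}\ \text{ if }N\ge T^\zeta.\tag{5}$$
For the first bound, apply the lemma with a smaller $\zeta$ and $\ell=\lfloor|x|/3\rfloor$, and use that $\omega$ is a product state. For the second, take $\ell=\lfloor N/10\rfloor$ when $|x|\le N/4$, and use the first bound otherwise.

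These estimates justify the limits and spatial summations below. Differential identities pass to the limit in integrated form.

For $k\in\frac{2\pi}N\mathbb Z$, put
$$\hat A(k)=N^{-1/2}\sum_xe^{\mathrm ikx}(A_x-\omega(A)),\qquad\hat A=\hat A(0),\qquad M_t=\frac1t\int_0^tP_s\,ds .$$
Then $\|\hat A(k)\|\le C$ and $\|M_t\hat g\|^2\to K_g(t)/t$. Hence $\alpha(K_g)\le1$.

The function $S$ is real, because $\xi_0$ commutes with the density matrix. Define
$$\delta(k,t)=\sum_x\big(1-\cos k(x-vt)\big)S(x,t),\qquad k\in\mathbb R.$$
Conservation of $Q$ gives $\sum_xS(x,t)=\chi$, also on rings. The ring version of $\delta$ is therefore
$$\delta_N(k,t)=\operatorname{Re}\langle\hat\xi(k),(1-e^{-\mathrm ikvt}P_t)\hat\xi(k)\rangle .$$

**Lemma 6.** *The following hold.*

1. $\sum_xxS(x,t)=\chi vt$.
2. $K_w\le D$, *with equality in classes (U) and (H).*
3. $0\le\delta(k,2t)\le4\delta(k,t)$. *In particular, $\alpha(D)\le1$.*

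*Proof.* (1) The continuity equation gives $\partial_t\sum_xxS=\sum_x\omega(\xi_0P_tj_x)$. On a ring the right side equals $\partial_\epsilon\omega^\epsilon(P_tj)|_{\epsilon=0}$, which is $\chi v$ by stationarity.

(2) Fix $t$, take $k=2\pi/N$, and put $U=e^{-\mathrm ikvt}P_t$. Since $\partial_tP_t\hat\xi(k)=(e^{\mathrm ik}-1)P_t\hat j(k)$,
$$(U-1)\hat\xi(k)=\mathrm ik\int_0^tP_s\hat w(k)\,ds+O(k^2).$$
Apply (4), divide by $k^2$, and let $N\to\infty$.

(3) Use $1-U^2=2(1-U)-(1-U)^2$, Cauchy–Schwarz and (4) to get $0\le\delta_N(k,2t)\le4\delta_N(k,t)$. Now approximate a given real $k$ by ring momenta. Dividing by $k^2$ and letting $k\to0$ gives $D(2t)\le2D(t)$. In class (L), $D$ is bounded on $[1,2]$, so $D(t)=O(t)$. In the other classes this follows from $D=K_w$. ∎

## 3. Proof of Theorem 1

We compare resolvents with those of the totally asymmetric simple exclusion process (TASEP). For classical exclusion processes this strategy is due to [9, 10]. The new ingredients are a noncommutative comparison in Steps 1–2, and a way to obtain a lower bound at every time in Step 4.

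### Step 1. The Dirichlet form and a reference chain

Expanding the commutators gives
$$(\mathcal L+\tilde{\mathcal L})A=-\tfrac12\sum_{x,i}\big([L_{i,x}^\dagger,[L_{i,x},A]]+[L_{i,x},[L_{i,x}^\dagger,A]]\big).$$
By (3), it follows that
$$\mathcal E(A):=-\operatorname{Re}\langle A,\mathcal LA\rangle=\tfrac14\sum_{x,i}\big(\|[L_{i,x},A]\|^2+\|[L^\dagger_{i,x},A]\|^2\big).$$
Let $\mathcal B_x$ be the unital $*$-algebra generated by the $L_{i,x}$, and let $E_x$ be the orthogonal projection onto its commutant.

The Hilbert space of observables is a tensor product over sites. The $x$-th term of $\mathcal E$ is the quadratic form of a fixed nonnegative two-site matrix tensored with the identity. Its kernel is the range of $E_x$. Hence
$$c\,\mathcal N(A)^2\le\mathcal E(A)\le C\,\mathcal N(A)^2,\qquad\mathcal N(A)^2:=\sum_x\|(1-E_x)A\|^2.\tag{6}$$

We next identify $\mathcal B_x$. Since $\kappa\ne0$, (2) shows that it contains $\sigma^3_x-\sigma^3_{x+1}$. It therefore contains the projections onto $|{\uparrow\downarrow}\rangle$ and $|{\downarrow\uparrow}\rangle$. Some $a_i$ or $b_i$ is nonzero, so multiplying $L_{i,x}$ on the two sides by these projections shows that $\sigma_x^\pm\sigma_{x+1}^\mp\in\mathcal B_x$.

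The unital algebra generated by $\sigma_x^\pm\sigma_{x+1}^\mp$ contains $\sigma^3_x-\sigma^3_{x+1}$, $\sigma_x^3\sigma^3_{x+1}$ and the swap of the two sites. Thus $\mathcal B_x$ is generated by $\sigma_x^-\sigma_{x+1}^+$ and the operators $(c_i+d_i)(\sigma^3_x+\sigma^3_{x+1})$. It also contains $h_x-\nu\sigma_x^3$.

Define a reference chain $\mathcal L^0$ with Hamiltonian density $\nu\sigma^3_x$ and jump operators
$$\sqrt{|\kappa|}\,\sigma_x^-\sigma_{x+1}^+\qquad\text{and}\qquad(c_i+d_i)(\sigma^3_x+\sigma^3_{x+1}).$$
If $\kappa<0$, replace the first operator by its adjoint. This chain has the same $\kappa$ and the same algebras $\mathcal B_x$, so it satisfies (6) with the same $\mathcal N$.

On functions of the $\sigma^3_x$, the operator $\mathcal L^0$ is exactly the TASEP generator with rate $|\kappa|$, and $\omega$ is a Bernoulli measure. A superscript $0$ will refer to this chain.

### Step 2. Comparison of resolvents

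Let $\Gamma_x=\mathcal L_x-\mathcal L_x^0$ and $\Gamma=\sum_x\Gamma_x$. On the commutant of $\mathcal B_x$, both local generators equal $\mathrm i\nu[\sigma_x^3,\cdot\,]$. By (2) and (3), their adjoints also agree there. Thus $\Gamma_xE_x=E_x\Gamma_x=0$, and
$$|\langle A,\Gamma B\rangle|\le C\,\mathcal N(A)\,\mathcal N(B).\tag{7}$$

The current is $j_x=\mathcal L_x\sigma^3_{x+1}$, and the two chains have the same flux. Therefore $w_x-w_x^0=\Gamma_x\sigma^3_{x+1}\in\ker E_x$. By Cauchy–Schwarz,
$$|\langle\hat w-\hat w^0,A\rangle|\le C\,\mathcal N(A).\tag{8}$$

For $\lambda>0$, set $u_\lambda=(\lambda-\mathcal L)^{-1}\hat w$ and $y_\lambda=(\lambda-\mathcal L^*)^{-1}\hat w$. Then
$$R_N(\lambda):=\operatorname{Re}\langle\hat w,u_\lambda\rangle=\lambda\|u_\lambda\|^2+\mathcal E(u_\lambda)=\lambda\|y_\lambda\|^2+\mathcal E(y_\lambda).\tag{9}$$
We have $\langle\hat w^0,u_\lambda\rangle=\langle y^0_\lambda,(\lambda-\mathcal L^0)u_\lambda\rangle=\langle y_\lambda^0,\hat w+\Gamma u_\lambda\rangle$. Consequently,
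$$\langle\hat w,u_\lambda\rangle-\langle y_\lambda^0,\hat w^0\rangle=\langle\hat w-\hat w^0,u_\lambda\rangle+\langle y_\lambda^0,\hat w-\hat w^0\rangle+\langle y_\lambda^0,\Gamma u_\lambda\rangle .$$
By (6)–(9),
$$|R_N-R_N^0|\le C\Big(\sqrt{R_N}+\sqrt{R^0_N}+\sqrt{R_NR_N^0}\Big).$$
The limit $R=\lim_NR_N$ exists by dominated convergence in the Laplace integral for the resolvent. Young's inequality now gives, uniformly in $\lambda$,
$$c\,(1+R^0(\lambda))\le1+R(\lambda)\le C\,(1+R^0(\lambda)).\tag{10}$$

### Step 3. The classical input

The adjoint chain $\tilde{\mathcal L}$ also belongs to the family (1), with $\kappa$ and $v$ replaced by $-\kappa$ and $-v$. A tilde will refer to this chain.

Put $G(x)=\operatorname{Cov}(\tilde j_0,P_tj_x)$. The two continuity equations give
$$\partial_t^2S(x,t)=\langle\tilde{\mathcal L}\xi_0,P_t\mathcal L\xi_x\rangle=2G(x)-G(x-1)-G(x+1).$$
The vector $\hat\xi$ is fixed by $P_t$ and $P_t^*$, and is orthogonal to $\hat w$ and $\hat{\tilde w}$. Hence $\sum_xG(x)=\lim_N\langle\hat{\tilde w},P_t\hat w\rangle-\chi v^2$. Lemma 6 gives $tD(t)=\sum_xx^2S(x,t)-\chi v^2t^2$. Combining these identities,
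$$(tD(t))''=-2\lim_N\langle\hat{\tilde w},P_t\hat w\rangle.\tag{11}$$

For the reference chain, $\hat{\tilde w}{}^0=-\hat w^0$, because every ring configuration has equally many $\uparrow\downarrow$ and $\downarrow\uparrow$ bonds. Taking the Laplace transform of (11),
$$\lambda^2\int_0^\infty e^{-\lambda t}\,tD^0(t)\,dt=\text{const}+2R^0(\lambda).$$

The Balázs–Seppäläinen theorem [8, Corollary 2.4] states that stationary TASEP at any density in $(0,1)$ satisfies $ct^{1/3}\le D^0(t)\le Ct^{1/3}$ for all large $t$. Together with (10), it gives
$$c\lambda^{-1/3}\le R(\lambda)\le C\lambda^{-1/3}\qquad\text{for all small }\lambda>0.\tag{12}$$
The upper bound extends to all $\lambda>0$, since $R(\lambda)\le C/\lambda$.

### Step 4. Bounds at every time

Let $I_N(t)=\|\int_0^tP_s\hat w\,ds\|$ and $I(t)=\lim_NI_N(t)=\sqrt{tK_w(t)}$. We have
$$\int_0^TP_s\hat w\,ds=\lambda\int_0^TP_su_\lambda\,ds+u_\lambda-P_Tu_\lambda .$$
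Taking $\lambda=1/T$ and using (9) and (12),
$$I(T)\le3\sqrt{T\,R(1/T)}\le CT^{2/3}\qquad(T>0).\tag{13}$$

For the lower bound, let $\Lambda>1$. The resolvent identity and (9) give
$$R_N(\lambda)-R_N(\Lambda\lambda)=(\Lambda-1)\lambda\operatorname{Re}\langle y_{\Lambda\lambda},u_\lambda\rangle\le\sqrt{\Lambda\lambda\,R_N(\Lambda\lambda)}\;\|u_\lambda\|.$$
Integration by parts gives $\|u_\lambda\|\le\lambda\int_0^\infty e^{-\lambda t}I_N(t)\,dt$. By (12), we can fix $\Lambda$ so large that $R(\lambda)-R(\Lambda\lambda)\ge c\lambda^{-1/3}$ for small $\lambda$. Letting $N\to\infty$, we obtain
$$\lambda\int_0^\infty e^{-\lambda t}I(t)\,dt\ge c\lambda^{-2/3}\qquad\text{for small }\lambda.$$

Since $P_t$ is a contraction, $I$ is subadditive. Together with (13), this gives $I(t)\le(t/T)I(T)+CT^{2/3}$ for all $t,T>0$. Therefore
$$c\lambda^{-2/3}\le\frac{I(T)}{\lambda T}+CT^{2/3}.$$
Take $\lambda=\epsilon/T$, with $\epsilon$ small and fixed. Then $I(T)\ge cT^{2/3}$ for every $T\ge1$. With Lemma 6, this proves $ct^{1/3}\le K_w(t)\le D(t)$.

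For the upper bound on $D$, evaluate (11) at time $s+s'$ and integrate over $[0,t]^2$. This yields
$$2t\,|D(2t)-D(t)|\le2\tilde I(t)I(t)\le Ct^{4/3},$$
where (13) has been applied to both chains. Since $D$ is bounded on $[1,2]$, summing over dyadic scales gives $D(t)\le Ct^{1/3}$. This proves (a).

### Step 5. Conserved quantities

Let $\mathcal W$ be the linear span of the local observables that lie in $\ker E_x$ for some $x$. For $A\in\mathcal W$, the argument for (8) gives $|\langle\hat A,B\rangle|\le C\mathcal N(B)$.

Define $R_A$ by (9) with $A$ in place of $w$. Then $R_A\le C\sqrt{R_A}$, so $R_A$ is bounded. The first inequality in (13) gives $\|M_TA\|_1\le CT^{-1/2}$. By contractivity, $M_T\to0$ strongly on the closure $\overline{\mathcal W}\subset\mathcal H_1$. It therefore suffices to prove that $\mathcal H_1=\mathbb C\xi_0+\overline{\mathcal W}$.

Conjugation by a unitary $U\in\mathcal B_x$ is an isometry that fixes the range of $E_x$ pointwise. Hence $A-UAU^\dagger\in\mathcal W$ for every local $A$. Local observables are spanned by the constants, which vanish in $\mathcal H_1$, and by products of the operators $\sigma_x^\pm$ and $\xi_x$ at distinct sites.

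Suppose such a product contains a factor $\sigma^\pm$, and let $x$ be the rightmost site with such a factor. Conjugation by $\sigma_x^3\sigma_{x+1}^3$ reverses the sign of the product, so the product lies in $\mathcal W$.

The remaining products are $\xi_Y=\prod_{x\in Y}\xi_x$. Using swaps, $\xi_Y-\xi_{Y'}\in\mathcal W$ whenever $|Y|=|Y'|$. If $|Y|\ge2$, choose $n$ such sets $Y'$, no two of which are translates. The corresponding vectors $\xi_{Y'}$ are orthogonal in $\mathcal H_1$ and have equal norms, so their average tends to zero as $n\to\infty$. Thus $\xi_Y\in\overline{\mathcal W}$. The case $|Y|=1$ is the magnetization. This proves (b). ∎

## 4. Proof of Theorem 2

As in Mazur's bound [17] and in [3, 4], we test the current against an almost conserved quantity. Controlling the evolution of a quadratic charge would require dynamical correlations of order higher than two. We use its *square root* instead. This is a Lipschitz function of the long-wavelength modes, so the two-point function controls its evolution.

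### 4.1 The test observable

Let $m<N$ be odd, let $\theta=m/N$, and set
$$\mathcal K=\{2\pi l/N:\ l\in\mathbb Z,\ |l|<m/2\}.$$
Let $\Pi$ be the orthogonal projection of $\mathbb R^N$ onto these $m$ Fourier modes. The $\xi_x$ commute, and under $\omega$ they are independent, identically distributed and centered. Define
$$X=\big(m+|\Pi\xi|^2\big)^{1/2}=\Big(m+\sum_{k\in\mathcal K}|\hat\xi(k)|^2\Big)^{1/2}.$$

**Lemma 7.** *If $m$ is sufficiently large and $\theta$ is sufficiently small, then*
$$\operatorname{Var}X\le C,\qquad\|(1-P_t^*)X\|^2\le2\sum_{k\in\mathcal K}\delta_N(k,t),\qquad|\langle X,\hat g\rangle|\ge c\sqrt\theta ,$$
*with constants independent of $m$ and $N$.*

*Proof.* **First bound.** Independence gives $\mathbb E|\Pi\xi|^2=\chi m$ and $\operatorname{Var}|\Pi\xi|^2\le C\sum_{x,y}\Pi_{xy}^2=Cm$. Now use
$$\big|X-\sqrt{m+\chi m}\big|\le m^{-1/2}\big||\Pi\xi|^2-\chi m\big|.$$

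**Second bound.** There is a pair of random vectors $(\eta,\eta')$, each distributed as $\xi$, such that
$$\mathbb E[f_1(\eta)f_2(\eta')]=\omega\big(f_1(\xi)\,P_tf_2(\xi)\big).$$
In class (H), take the values of $\xi$ at times $0$ and $t$.

In the quantum classes, let $\mathbf 1_\eta$ be the joint spectral projections of the $\xi_x$, and give $(\eta,\eta')$ the weight $\omega(\mathbf 1_\eta P_t\mathbf 1_{\eta'})$. This weight is nonnegative because $P_t$ is positive and $\mathbf 1_\eta$ commutes with the density matrix. The marginals are correct because $P_t$ is unital and preserves $\omega$.

The function $X$ is 1-Lipschitz in the moduli of the Fourier modes. Hence
$$|X(\eta)-X(\eta')|^2\le\sum_{k\in\mathcal K}|\hat\eta(k)-e^{-\mathrm ikvt}\hat\eta'(k)|^2 .$$
Taking expectations gives $2\langle X,(1-P_t)X\rangle\le2\sum_k\delta_N(k,t)$. Now apply (4).

**Third bound.** By translation invariance, $\langle X,\hat g\rangle=\sqrt N\,\omega(Xg)$. Let $\mathcal I$ be a fixed interval supporting $g$. Then $\omega(Xg)=\mathbb E[X\bar g]$, where $\bar g$ is the conditional expectation of $g$ given $\xi$. In the quantum classes this means $\bar g(\eta)=\omega(\mathbf 1_\eta g)/\omega(\mathbf 1_\eta)$.

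The variable $\bar g$ depends only on $(\xi_x)_{x\in\mathcal I}$ and has all moments. Put $Z=\sum_{x\in\mathcal I}\xi_x$. Since $\omega^\epsilon(g)=\mathbb E[\bar ge^{\epsilon Z}]/\mathbb E[e^{\epsilon Z}]$, the hypothesis on $g$ says that
$$\mathbb E\bar g=\mathbb E[\bar gZ]=0,\qquad\mathbb E[\bar gZ^2]=\gamma.\tag{14}$$

The columns $\Pi_x$ of $\Pi$ satisfy $|\Pi_x|^2=\theta$ and $|\Pi_x-\Pi_0|\le\pi|x|\theta^{3/2}$. Write $\Pi\xi=Y+z$, where
$$Y=\sum_{x\notin\mathcal I}\xi_x\Pi_x,\qquad z=Z\Pi_0+\rho,\qquad\rho=\sum_{x\in\mathcal I}\xi_x(\Pi_x-\Pi_0).$$
In every $L^p$ with $p<\infty$, we have $|z|=O(\theta^{1/2})$ and $|\rho|=O(\theta^{3/2})$. The vector $Y$ is independent of $(\xi_x)_{x\in\mathcal I}$. It satisfies $\mathbb E|Y|^2\le\chi m$, and $\mathbb E(Y\cdot y)^2\le\chi|y|^2$ for every deterministic $y$.

Put $X_0=(m+|Y|^2)^{1/2}\ge\sqrt m$. Along any unit-speed line, the third derivative of $(m+|\cdot|^2)^{1/2}$ is at most $3/m$ in absolute value. Taylor's formula gives
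$$X=X_0+\frac{Y\cdot z}{X_0}+\frac{|z|^2}{2X_0}-\frac{(Y\cdot z)^2}{2X_0^3}+O\Big(\frac{|z|^3}m\Big).$$
Multiply by $\bar g$, take expectations, and use independence and (14). The five terms contribute as follows.

- The first contributes zero.
- In the second, the part containing $Z\Pi_0$ contributes zero, and the rest is $O(\theta^{3/2}m^{-1/2})$.
- The third contributes $\frac12\gamma\theta\,\mathbb E[X_0^{-1}]+O(\theta^2m^{-1/2})$.
- The fourth contributes $O(\theta m^{-3/2})$.
- The fifth contributes $O(\theta^{3/2}m^{-1})$.

By Jensen's inequality, $\mathbb E[X_0^{-1}]\ge((1+\chi)m)^{-1/2}$. Therefore
$$|\omega(Xg)|\ge\theta m^{-1/2}\big(c-C\sqrt\theta-C/m\big).$$
Multiplying by $\sqrt N$ proves the claim. ∎

### 4.2 From zero to nonzero wave number

The diffusivity $D$ describes $\delta(k,t)$ only in the limit $k\to0$. Since $S$ can change sign, we need a separate argument at nonzero $k$.

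**Lemma 8.** *Suppose that $D(t)=O(t^{1-b'})$ with $0<b'<1$, and let $\zeta>1$. Then for all $k\in\mathbb R$ and $t\in\{1,2,4,\dots\}$,*
$$\delta(k,t)\le Ck^2t^2\big(t^{-b'}+|k|^{b'/\zeta}\big).$$

*Proof.* Let $F(k,t)=\delta(k,t)/(kt)^2$, extended continuously by $F(0,t)=D(t)/(2t)$. By Lemma 6 and (5),
$$0\le F(k,2t)\le F(k,t)\le F(k,1)\le C.$$
Put $\sigma=b'/\zeta<1$ and $\ell=t^\zeta$, so that $t^{-b'}=\ell^{-\sigma}$. Let $\Lambda_n$ be the supremum of $F(k,t)/(\ell^{-\sigma}+|k|^\sigma)$ over real $k$ and dyadic $t\in[1,2^n]$. It is finite, and we must bound it uniformly in $n$.

Fix such a $t$. Let $F_0(k)$ be obtained from $F(k,t)$ by restricting the sum in $\delta$ to $|x|\le\ell$. By (5), uniformly in $k$,
$$|F(k,t)-F_0(k)|\le Ct^{-2}\le C\ell^{-\sigma}.$$
The identity
$$\frac{1-\cos ky}{k^2}=\frac12\int(|y|-|z|)_+\,e^{\mathrm ikz}\,dz$$
shows that $F_0$ is even, with Fourier transform supported in $|z|\le(1+|v|)\ell$.

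Choose a Schwartz function $\phi$ whose Fourier transform equals $1$ on $[-1-|v|,1+|v|]$. Then $F_0$ equals its convolution with $\ell\phi(\ell\,\cdot)$. For $|k|\le1/\ell$, this gives
$$|F_0''(k)|\le\ell^2\int|\phi''(p)|\,|F_0(k-p/\ell)|\,dp\le C(1+\Lambda_n)\ell^{2-\sigma}.$$
Let $0<\epsilon<1$. Since $F_0'(0)=0$ and $F(0,t)\le C\ell^{-\sigma}$,
$$F(k,t)\le C(1+\epsilon^2\Lambda_n)\,t^{-\zeta\sigma}\qquad\text{whenever }|k|t^\zeta\le\epsilon.\tag{15}$$
Here $C$ is independent of $\epsilon$ and $n$.

If $|k|\le\epsilon<|k|t^\zeta$, let $s<t$ be the largest dyadic time with $|k|s^\zeta\le\epsilon$. Applying (15) at time $s$ gives
$$F(k,t)\le F(k,s)\le C(1+\epsilon^2\Lambda_n)(|k|/\epsilon)^\sigma .$$
If $|k|>\epsilon$, then $F(k,t)\le C\le C(|k|/\epsilon)^\sigma$.

Together, the three cases give $\Lambda_n\le C/\epsilon+C\epsilon\Lambda_n$. Choosing $\epsilon$ with $C\epsilon\le1/2$ completes the proof. ∎

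### 4.3 Conclusion of the proof

The first inequality of Theorem 2 is trivial if $\alpha(K_g)=1$ or $\alpha(D)=1$. Otherwise, choose
$$0<b<1-\alpha(K_g),\qquad0<b'<1-\alpha(D),\qquad\zeta>1.$$
Let $T\to\infty$ through powers of two, and put $N=\lceil T^\zeta\rceil$. Choose odd $m$ with $\theta=m/N\sim BT^{-b}$, where $B$ is a large constant to be fixed. Then $m\to\infty$ and $\theta\to0$, so Lemma 7 applies.

By (5), for every $n$ and uniformly in $t\le T$,
$$\|M_t\hat g\|^2=K_g(t)/t+O(N^{-n}),\qquad\delta_N(k,t)=\delta(k,t)+O(k^2N^{-n}).$$
Since $|k|\le\pi\theta$ on $\mathcal K$, Lemmas 7 and 8 give, for dyadic $t\in[1,T]$,
$$\|M_t\hat g\|\le Ct^{-b/2},\qquad\|(1-P_t^*)X\|\le C\sqrt m\,\theta\,t\,\big(t^{-b'/2}+\theta^{b'/(2\zeta)}\big).\tag{16}$$
For $s\le1$ we have $\delta_N(k,s)\le Ck^2$, and so $\|(1-P_s^*)X\|\le C\sqrt m\,\theta$. None of these constants depends on $B$.

The relation $M_{2t}=\frac12(1+P_t)M_t$ gives the telescoping identity
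$$1=M_T+(1-M_1)+\frac12\sum_{t=1,2,4,\dots,T/2}(1-P_t)M_t .$$
Apply it to $\hat g$ and take the inner product with $X$. Since $M_T\hat g$ has mean zero, the first term is at most $\sqrt{\operatorname{Var}X}\,\|M_T\hat g\|$. Lemma 7 and (16) therefore yield
$$c\sqrt\theta\le CT^{-b/2}+C\sqrt m\,\theta\Big[1+\sum_tt^{1-b/2}\big(t^{-b'/2}+\theta^{b'/(2\zeta)}\big)\Big].$$

Fix $B$ so large that the term $CT^{-b/2}$ can be absorbed into the left side. Since $b+b'<2$, both dyadic sums are dominated by their last terms. Squaring and using $m\theta=N\theta^2\le C_BT^{\zeta-2b}$, we obtain
$$1\le C_B\,T^{\zeta+2-3b}\big(T^{-b'}+T^{-bb'/\zeta}\big).\tag{17}$$

The second term in parentheses is the larger. Letting $T\to\infty$ and then $\zeta\downarrow1$ gives $3(1-b)\ge bb'$. Letting $b$ and $b'$ increase to their upper limits proves the first inequality.

For the second inequality, we may assume that $\alpha(K_g)<1$ and $\alpha(D_{\rm abs})<1$. Take $0<b'<1-\alpha(D_{\rm abs})$, and replace Lemma 8 by the immediate bound $\delta(k,t)\le\frac12k^2\,tD_{\rm abs}(t)$. The second term in (17) is then absent, and we obtain $3(1-b)\ge b'$. ∎

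## 5. Proofs of the corollaries

**Proof of Corollary 3.** By the definitions of $v$ and $w$,
$$\omega^\epsilon(w)=\tfrac12\chi^2\mathsf j''\epsilon^2+O(\epsilon^3).$$
Apply Theorem 2 with $g=w$, and use $K_w\le D\le D_{\rm abs}$. This gives
$$3\alpha(D)\ge(1-\alpha(D))^2,\qquad3\alpha(D_{\rm abs})\ge1-\alpha(D_{\rm abs}).$$
The smaller root of $3a=(1-a)^2$ is $\alpha_*$, which proves both claims. ∎

**Proof of Corollary 4.** Write $\pi_x=s_1(r_x-\omega(r))+s_2(e_x-\omega(e))$. Integration by parts gives
$$\omega\big((V'+\mathsf P)f\big)=\beta^{-1}\omega(\partial_rf).$$
Taking $f=1$ gives $\omega(V')=-\mathsf P$. Taking $f=r$ shows that $\pi_0\ne0$. Taking $f=\pi_0$ gives $s_2\mathsf P-s_1=\beta\,\omega(\pi_0^2)>0$.

Put $v_s=\sqrt{s_2\mathsf P-s_1}$, and take as the charge the sound mode
$$q_x=\pi_x+v_sp_x .$$
The currents of $r$, $p$ and $e$ are $-p_{x+1}$, $-V'(r_x)$ and $-p_{x+1}V'(r_x)$, respectively. The current of $q$ is therefore
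$$j_x=v_s\mathsf P+v_sq_x+v_s^2(p_{x+1}-p_x)+s_2g_x^e+v_sg_x^p .$$

The observable $g^p$ is centered and orthogonal to $q$, so $\omega^\epsilon(g^p)=O(\epsilon^2)$. Independence of distinct sites gives
$$\omega^\epsilon(g^e)=\omega^\epsilon(p)\,\omega^\epsilon(-V'-\mathsf P)=v_s^3\beta^{-2}\epsilon^2+O(\epsilon^3).\tag{18}$$
It follows that $v=v_s$ and $\hat w=s_2\hat g^e+v_s\hat g^p$. By Lemma 6,
$$D=K_w\le2s_2^2K_e+2v_s^2K_p .$$

Let $a=\max\{\alpha(K_e),\alpha(K_p)\}$, so that $\alpha(D)\le a$. By (18), Theorem 2 applies to $g^e$ and gives
$$3\alpha(K_e)\ge(1-\alpha(K_e))(1-a).$$
Hence $3a\ge(1-a)^2$, which means $a\ge\alpha_*$. If $\alpha(K_e)=0$, the same inequality forces $\alpha(K_p)=1$. ∎

## Appendix. Ergodicity along all but countably many rays

The almost-everywhere ergodic theorem of [1] shows that ray-averaged connected correlations vanish for rational directions and almost every speed. Irrational directions are left open there. The following version covers all directions, puts an absolute value inside the average, and needs no Lieb–Robinson bound. Its proof adapts the spectral argument of Pugh–Shub and of Robinson–Rosenblatt–Şahin [18].

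**Proposition 9.** *Let $\iota_x\tau_t$ be a strongly continuous action of $\mathbb Z^d\times\mathbb R$ on a separable unital C\*-algebra. Let $\omega$ be an invariant state that is clustering in space. There is a countable set $\mathcal V\subset\mathbb R^d$ such that, for all $v\notin\mathcal V$ and all $A,B$,*
$$\lim_{T\to\infty}\frac1T\int_0^T\big|\omega(\iota_{\lfloor vt\rfloor}\tau_t(A)B)-\omega(A)\omega(B)\big|^2dt=0 .$$

*Proof.* Consider the GNS unitary representation on the orthogonal complement of the cyclic vector. By separability, it has a finite measure $\mathsf m$ of maximal spectral type on $[0,2\pi)^d\times\mathbb R$. Its matrix coefficients are the functions
$$C_f(x,t)=\int e^{\mathrm i(k\cdot x-Et)}f\,d\mathsf m,\qquad f\in L^1(\mathsf m).$$
Up to complex conjugation, these include all connected correlations. The formula also defines $C_f$ for real $x$. It is Lipschitz in $x$, uniformly in $t$, and a fixed shift of $x$ only changes $f$.

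Clustering gives $C_f(x,0)\to0$ as $x\to\infty$ in $\mathbb Z^d$, for every $f$. Using finite nets of shifts in $[0,1]^d$, the same holds as $x\to\infty$ in $\mathbb R^d$. By Wiener's lemma, $\mathsf m\{k\cdot y=s\}=0$ for all $y\ne0$ and $s\in\mathbb R$.

Hence any two distinct hyperplanes $\{E=k\cdot v+s\}$ meet in a null set, and only countably many of them have positive measure. Let $\mathcal V$ be the set of their slopes $v$.

For $v\notin\mathcal V$, Wiener's lemma gives $T^{-1}\int_0^T|C_f(vt-y,t)|^2dt\to0$ for each fixed $y$. Approximating $vt-\lfloor vt\rfloor$ by points of a finite net in $[0,1]^d$ finishes the proof. ∎
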